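\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\e}{\varepsilon}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
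\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\add}{add}

\title[On the locality of modulo $p$ representations]{On the locality of modulo $p$ representations of $\GL_2(F)$ in the cohomology of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be any finite extension of $\Q_p$, $p>2$. We prove that the modulo $p$ representation of $\GL_2(F)$ cut out by a Galois representation in the cohomology of a compact unitary Shimura curve depends, up to a multiplicity, only on the local Galois representation. The latter is assumed to be irreducible, or a non-split extension of characters whose ratio is not $1$ or $\omega^{\pm1}$. For $F=\Q_p$ such a statement is due to Emerton, and we treat $F\neq\Q_p$.
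\end{abstract}
\maketitle

\section{Introduction}
Fix an odd prime $p$ and an extension $F/\Q_p$ of finite degree $d$, and put $k=\overline{\mathbb F}_p$.
The classification of the irreducible admissible $k$-representations of a reductive group over $F$ was reduced to the supersingular case by Barthel--Livn\'e~\cite{BL} for $\GL_2$, by Herzig~\cite{Her} for $\GL_n$, by Abe~\cite{Abe} for split groups and by Abe--Henniart--Herzig--Vign\'eras~\cite{AHHV} in general.
The motivation for this work is a modulo $p$ Langlands correspondence, and here the obstacle appears already for $G=\GL_2(F)$.
When $d\ge2$, Breuil and Pa\v{s}k\=unas~\cite{BP} found far more supersingular representations than there are representations $\rho\colon G_F\to\GL_2(k)$.

The cohomology of a Shimura curve provides a candidate $\pi$ for the representation attached to $\rho$. Its definition uses a global Galois representation extending $\rho$.
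The \emph{locality conjecture} says that $\pi$ depends only on $\rho$, up to a multiplicity (see \cite{BDJ,Bre}).
For modular curves it is a theorem of Emerton~\cite{Eme}.
For unramified $F$ and generic $\rho$, some invariants of $\pi$ are known to be local, for example its diagram~\cite{DL} and, for semisimple $\rho$, its multivariable $(\varphi,\cO_F^\times)$-module~\cite{BHHMS}.
To our knowledge the conjecture itself was open for every $F\ne\Q_p$; see \cite{BH+} for a recent discussion.
In this paper we prove it for unitary Shimura curves.

A \emph{global datum} consists of a compact unitary Shimura curve, a place $v$ of its reflex field with completion $F$, a level away from $v$, and a maximal ideal $\m$ of the Hecke algebra whose Galois representation $\overline r$ is irreducible (subsection~\ref{subsec:Shimura}).
Let $\widetilde H^1$ be the cohomology with coefficients in $k$ and infinite level at $v$.
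Then $\widetilde H^1[\m]=\overline r\otimes\pi$ for an admissible representation $\pi$ of $G$.
Let $\omega$ be the modulo $p$ cyclotomic character, and assume $d\geq2$ from now on.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:A}
Let $\rho\colon G_F\to\GL_2(k)$ be irreducible, or a non-split extension of two characters whose ratio is not $1,\omega,\omega^{-1}$.
There is an admissible representation $\pi(\rho)$ of $G$ such that, for every global datum with $\overline r|_{G_F}\simeq\rho$, we have $\pi\simeq\pi(\rho)^{\oplus m}$ for some $m\ge1$.
\end{thm}

There is no hypothesis on the ramification of $F$, no Taylor--Wiles hypothesis and no multiplicity one hypothesis.

We also describe $\pi(\rho)$.
Put $P=\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$ and $U=\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$.
We write $\approx$ for an isomorphism of $P$-representations modulo those on which $U$ acts trivially.
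The nontrivial characters of $U$ with values in perfectoid $k$-algebras are parameterized by a perfectoid space $Z$. The quotient $Z/F^\times$ is the space of divisors of degree $d$ on the Fargues--Fontaine curve.
Hence $\rho$ has a symmetric power $\rho^{(d)}$, which is an equivariant sheaf on $Z$.
Put
\[
\sP(\rho)=H^{d-1}(Z,\rho^{(d)}\otimes_k\cO/\cO^+)\otimes\eta^{-1},
\]
where $\eta$ is the fixed power of $\omega$ in Proposition~\ref{prop:inversion}.
For $d=1$ this formula is Colmez's description~\cite{Col} of the correspondence.

\begin{thm}[Theorem~\ref{thm:mirabolic}]\label{thm:B}
Assume that $\rho=\overline r|_{G_F}$ has only scalar endomorphisms. Then $\pi\approx\sP(\rho)\otimes M_0$ for a nonzero vector space $M_0$.
\end{thm}

The cases $p=2$ and $\rho$ split are not covered. Nor do we treat quaternionic curves, because we use the Igusa stack of \cite{Zha,DHKZ} in the Hodge type case.

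The proof goes as follows.
The homology of $U$ on $\widetilde H^1_\m$, twisted by a character $D\in Z$, is a sheaf $\cW$ on $Z$ from which $\widetilde H^1_\m$ can be recovered.
View the Shimura curve over an untilt $y$, that is, over a divisor of degree one.
We show that for $y\notin D$ the space $\cW_D$ is a cohomology group which depends only on the divisor $D+y$.
So $y$ can be exchanged with any point of $D$.
The dependence on $y$ is the Galois action, and therefore so is the dependence on each point of $D$.

Several ideas are borrowed.
In the geometric Langlands program, Drinfeld~\cite{Dri} identified the Whittaker coefficients of an eigensheaf with symmetric powers.
Fargues~\cite{Far} introduced such sheaves on the Fargues--Fontaine curve, and Breuil--Herzig--Hu--Morra--Schraen~\cite{BHHMS} conjectured that they describe $\pi$ over an affinoid of $Z$.
The change of untilt is modelled on Scholze's tilting of the anticanonical tower~\cite{Sch15}.
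The passage from $P$ to $G$ follows an argument of Pa\v{s}k\=unas~\cite{Pas}.

The paper is arranged as follows.
Section~\ref{sec:prelim} lists the results which we quote.
Section~\ref{sec:Whittaker} defines $\cW$ and proves a Liouville theorem.
The geometric part of the proof is Section~\ref{sec:untilt}.
From it we compute $\cW$ in Section~\ref{sec:factor}, first outside the diagonals and then on them.
The two theorems are deduced in Section~\ref{sec:locality}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Let $\varpi$ be a uniformizer of $F$ and $q$ the cardinality of the residue field. We identify $k$ with the residue field of $\overline F$.
Let $B\subset G$ be the upper triangular subgroup.
We identify $U$ with $F$ and put $U_n=\varpi^{-n}\cO_F$.
The ring $\Lambda=\bigcup_nk[[U_n]]$ is perfect and acts on every smooth representation of $U$.
We write $\n$ for the augmentation ideal of $k[U]$, or of $\Lambda$.
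Since $\n^2=\n$, the $k[P]$-modules with trivial action of $U$ form a Serre subcategory. The symbol $\approx$ denotes an isomorphism in the quotient category.

The letter $S=\Spa(R,R^+)$ denotes an affinoid perfectoid space over $k$, and $\e\in R$ a pseudo-uniformizer.
A \emph{point} is $\Spa(L,\cO_L)$ with $L$ algebraically closed.
Products are taken over $k$, and $\cO^+\subset\cO$ are the structure sheaves of characteristic $p$.
\emph{All statements on $R^+$-modules are meant in the sense of almost mathematics with respect to $(\e^{1/p^\infty})$.}

\subsection{Divisors and characters}
Let $\sO(m)$ be the usual line bundles on the Fargues--Fontaine curve of $F$.
Let $B_m(S)$ be the space of sections of $\sO(m)$, let $B_m^\times$ be the subsheaf of sections which are nonzero at each point of $S$, and put $\Div^m=B_m^\times/F^\times$.
We use the following facts; see \cite{Far}, \cite[II.1, II.2, IV.7]{FS} and \cite{SW}.
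\begin{enumerate}
\item[(D1)] $B_1$ is the universal cover of the Lubin--Tate group $\mathcal H$ over $k$. Thus $B_1^\times=\Spa E$ with $E=k((t^{1/p^\infty}))$, and $\varpi$ acts by $t\mapsto t^q$.
Let $C$ be the completed algebraic closure of $E$, which is the tilt of $\widehat{\overline F}$.
The Weil group $W_F$ acts $k$-linearly on $C$, and $\Div^1=\Spa C/W_F$.
\item[(D2)] There is a homomorphism $\Psi\colon B_d\to1+\cO^{\circ\circ}$ such that $\psi_D(u)=\Psi(uD)$ identifies $B_d(S)$ with the group of continuous characters $U\to1+R^{\circ\circ}$.
The sheaf $B_{d-1}$ is the universal cover of the dual $\mathcal H^\vee$, and $\Psi(\xi t)$ is the Cartier pairing of $\xi\in B_{d-1}$ and $t\in B_1$.
\item[(D3)] The map $\add\colon(\Div^1)^d\to\Div^d$ is proper, quasi-pro-\'etale and surjective. Its geometric fibers are the $S_d$-orbits.
\end{enumerate}
Put $Z=B_d^\times$. By (D2) it is the analytic locus of $\Spa k[[X_1^{1/p^\infty},\dots,X_d^{1/p^\infty}]]$, where $k[[U_0]]=k[[X_1,\dots,X_d]]$.

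For $y\colon S\to\Spa C$, let $t_y$ be its image in $B_1^\times(S)$.
We have $t_{gy}=a(g)t_y$ for a reciprocity map $a\colon W_F\to F^\times$.
Fix $w\in W_F$ with $a(w)=\varpi$.
Two $L$-points of $\Spa C$ are \emph{equivalent} if they lie in one $W_F$-orbit.

\subsection{Shimura curves}\label{subsec:Shimura}
Let $\mathbf F$ be the compositum of a totally real field and an imaginary quadratic field $\mathbf F_0$ in which $p$ splits. Let $v$ be a place with $\mathbf F_v=F$.
Take a hermitian plane over $\mathbf F$ whose signature, at the complex embeddings extending a fixed one of $\mathbf F_0$, is once $(1,1)$ and otherwise $(0,2)$.
Let $\mathbf G$ be its group of similitudes with rational multiplier.
The Shimura varieties of $\mathbf G$ are projective curves over $\mathbf F$.
After changing the multiplier by a power of $N_{F/\Q_p}\circ\det$, we can write $\mathbf G_{\Q_p}=\mathrm{Res}_{F/\Q_p}\GL_2\times G'$ so that the Hodge cocharacter has trivial component in $G'$.
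We normalize the first factor, up to the inverse transpose, so that (S2) below holds as written.

Fix a neat level away from $p$ and a compact open subgroup of $G'(\Q_p)$.
Let $X_K$ be the curve of level $K\subset G$, and put $\widetilde H^i=\varinjlim_KH^i(X_{K,\overline{\mathbf F}},k)$.
By the \emph{Hecke algebra} we mean the commutative $k$-algebra generated by the center of $\mathbf G(\mathbb A_f)$ and the spherical Hecke operators at the good primes which split in $\mathbf F_0$.
Let $\m$ be a maximal ideal in the support of $\widetilde H^1$ whose representation $\overline r\colon G_{\mathbf F}\to\GL_2(k)$, normalized by the Eichler--Shimura relation, is irreducible.
Put $H=\widetilde H^1_\m$ and $\rho=\overline r|_{G_F}$.

\begin{enumerate}
\item[(S1)] The Hecke algebra acts on $H$ through a dense subalgebra of a complete noetherian local $k$-algebra $\T$, and $H$ is a discrete $\T$-module.
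There is a lift $r$ of $\overline r$ to $\T$ such that $H=r\otimes_\T\Pi$ for an admissible representation $\Pi$ of $G$ (\cite{Cy}; see also \cite[\S5]{Sch18}). We put $\pi=\Pi[\m]$.
\end{enumerate}
The ideal $\m$ does not occur in degrees $0$ and $2$. By the Hochschild--Serre spectral sequence, $H$ and $\Pi$ are therefore injective as smooth representations of any compact subgroup of $G$.

Let $X=\varprojlim_KX_{K,F}^\diamond$. Its quotient by the absolute $q$-Frobenius lives over $\Div^1$.
For $y\colon S\to\Spa C$, let $X_y$ be the pull-back to $S$. Thus $X_y=X_{gy}$ for $g\in W_F$.
\begin{enumerate}
\item[(S2)] There is a v-stack $\mathcal I$ over $k$ with a map $\mathcal I\to\Bun_{\GL_2}$, $i\mapsto\cE_i$, such that $X_y$ classifies the triples $(i,e_1,e_2)$, where $i\in\mathcal I$ and $e_1,e_2$ are sections of $\cE_i$ such that $e_1\wedge e_2$ has divisor $y$.
The group $G$ acts on $(e_1,e_2)$ from the right, and the description is compatible with the Hecke correspondences away from $v$.
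\item[(S3)] The fiber of $\mathcal I$ over the $k$-point $\sO(1)\oplus\sO$ is the canonical compactification of a perfect affine scheme $\operatorname{Spec}A$. The action of $B_1=\mathcal Hom(\sO,\sO(1))$ on it comes from an action of the formal group $B_1$ on $\operatorname{Spec}A$.
\item[(S4)] We have $H^i(X_y,\cO^+/\e)=\widetilde H^i\otimes_kR^+/\e$. The identifications for $y$ and $gy$ differ by the action of $g$ on $\widetilde H^i$.
\end{enumerate}
Statement (S2) is the fiber product formula for the Igusa stack, together with its invariance under Frobenius \cite[Theorem I and \S5]{DHKZ}; we have trivialized the $G'$-bundle up to the level.
In (S3) the scheme is the Igusa variety over the ordinary locus \cite[\S4]{CS}, \cite[\S4]{DHKZ}.
Statement (S4) follows from the primitive comparison theorem \cite[Theorem~5.1]{Sch13}, by passing to the limit and using the flatness of $R^+$ over $\cO_C$.

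\section{Whittaker coefficients}\label{sec:Whittaker}
\subsection{Definition and inversion}
\begin{defn}
A \emph{bundle} on a v-sheaf assigns to each $S$ over it an $\e$-adically complete, $\e$-torsion free $R^+$-module $\cM^+(S)$ which is flat modulo $\e$, compatibly with completed base change.
We put $\cM=\cM^+[1/\e]$.
\end{defn}
At a point, $\cM$ is a Banach space and a morphism is a contraction.

\begin{lem}\label{lem:bundle}
Let $\cM$ be a bundle.
\begin{enumerate}
\item $\cM^+/\e$ is a v-sheaf with no higher cohomology on affinoids. In particular, sections and morphisms satisfy v-descent.
\item A morphism of bundles is zero, or an isomorphism, if it is zero, or an isometric isomorphism, at each point.
\item On a perfectoid space over $L$, a morphism from $\cM$ to a constant bundle $V\ho\cO$ which vanishes on a dense open subset is zero.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds for $\cO^+/\e$ by \cite[\S8]{Sch17}, and we tensor the \v Cech complexes with a flat module.
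By (1), we can check (2) on stalks modulo each $\e$. A stalk of $\cO^+/\e$ maps almost faithfully flatly to some $\cO_L/\e$, which gives (2).
For (3), the fibers of $\cM$ are topologically generated by local sections, and the locus where a $V$-valued function is nonzero is open.
\end{proof}

For a smooth representation $V$ of $U$, put $\Phi^i(V)=\varinjlim_nH^i(U_n,V)$, where the transition maps are the corestrictions.
Poincar\'e duality for $U_n\simeq\Z_p^d$ gives
\begin{equation}\label{eq:Tor}
\Phi^i(V)\simeq\Tor^\Lambda_{d-i}(k,V).
\end{equation}
This is compatible with the automorphisms $u\mapsto au$ of $U$, up to a fixed character of $a\in F^\times$, namely the orientation character.

Let $V$ be a smooth representation of $P$ of countable dimension which is injective for each $U_n$.
Then $V|_{U_n}$ is a direct sum of copies of $C^\infty(U_n,k)$.
Hence $\Phi^i(V\otimes-)=0$ for $i>0$. Moreover $(V\otimes(R^+/\e)(\psi_D))^{U_n}$ is free over $R^+/\e$ and commutes with base change.
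Therefore
\[
\cW^+_D(V)=\varprojlim_j\Phi^0\bigl(V\otimes_k(R^+/\e^j)(\psi_D)\bigr),\qquad D\in Z(S),
\]
defines a bundle on $Z$, with fibers of countable type.
It is $F^\times$-equivariant, because $\diag(1,a)$ maps $\cW_D$ to $\cW_{aD}$.
We write $\cW=\cW(H)$.

\begin{prop}\label{prop:inversion}
There is a character $\eta$ of $F^\times$, depending only on $F$, such that $H^i(Z,\cW(V)/\cW^+(V))\approx V\otimes\eta$ for $i=d-1$. For $i\ne d-1$ this group is $\approx0$.
\end{prop}
\begin{proof}
Cover $Z$ by the $d$ affinoids on which $|X_i|$ is maximal.
On each of them $\n$ generates $\cO^{\circ\circ}$, so almost zero modules are $\approx0$.
On the intersection indexed by $J$, the module $\cO/\cO^+$ has as a basis the monomials $X^m$, $m\in\Z[1/p]^d$, with $\sum m_j<0$ and $m_j\ge0$ for $j\notin J$.
So the \v Cech complex has cohomology only in degree $d-1$, and there it is the local cohomology group $\varinjlim_nH^d_{(X)}(k[[U_n]])$.
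The residue pairing against an invariant $d$-form identifies this group with $C_c^\infty(U,k)\otimes\eta$, where $\eta$ is a power of $\omega$.

Apply the exact functor $\Phi^0(V\otimes-)$ to the \v Cech complex.
Finally, the maps $f\mapsto\sum_{u\in U/U_n}u^{-1}f(u)$ on $U_n$-equivariant functions give $\Phi^0(V\otimes C_c^\infty(U,k))\simeq V$.
\end{proof}

\subsection{Bounded functions}
Fix a point $\Spa L$, and put $T=T_L=\Spa L\times\Spa C$.
This is a pro-finite \'etale cover of the punctured perfectoid open disc $\Spa L\times\Spa E$, which has coordinate $t$.

Embed $C$ into the field of Hahn series $k((t^\Q))$.
A function $f\in L\otimes_kC$ then has coefficients $f_s\in L$ for $s\in\Q$, and its supremum norm on $|t|=\lambda$ is
\begin{equation}\label{eq:Gauss}
|f|_\lambda=\sup_s|f_s|\lambda^s.
\end{equation}
Indeed, write $f=\sum v_i\otimes c_i$ with $c_i$ of distinct valuations $s_i$. Then both sides equal $\max|v_i|\lambda^{s_i}$.
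Since $L\otimes_kC$ is dense in the functions on each annulus, the coefficients and \eqref{eq:Gauss} extend to all functions on $T$.

\begin{lem}\label{lem:Liouville}
Let $\Sigma\subset T(L)$ be a finite union of $W_F$-orbits, and let $V$ be a Banach space of countable type over $L$.
Let $h$ be a bounded $V$-valued function on $T\setminus\Sigma$.
If $h(w^{n!}z)\to h(z)$ for each $L$-point $z$, then $h$ is constant.
\end{lem}
\begin{proof}
Applying continuous functionals, we may assume $V=L$.
It suffices to show that $h$ extends to $T$ and has a limit as $|t|\to0$.

First we prove the extension for a bounded function $h$ on $\mathcal A\setminus\Sigma_0$. Here $\mathcal A\subset\Spa L\times\Spa E$ is a closed annulus, and $\Sigma_0$ is a union of $\ell$ orbits of $\cO_F^\times$.
Since $H^1(\cO)=0$ on the perfected projective line, we have $h=h_0+h_1$, where $h_0\in\cO(\mathcal A)$ and $h_1$ is a bounded function on $\mathbb P^1\setminus\Sigma_0$ with $h_1(\infty)=0$.

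Let $P_n$ be the monic polynomial with roots $[b](z)$, where $z$ runs over representatives of the $\ell$ orbits and $b$ over representatives of $(\cO_F/\varpi^n)^\times$. Put $e_n=(q-1)q^{n-1}$.
We have $|[b](z)-[b']( z)|=|z|^{q^j}$ if $b-b'$ has valuation $j$.
For fixed $b$ and $0<j<n$, there are $(q-1)q^{n-j-1}$ such $b'$.
Hence $|P_n|^{1/e_n}\le|z|^{n-1}$ on the discs of radius $|z|^{q^n}$ around the roots, and these discs cover $\Sigma_0$. The same holds, with $n-1$ replaced by $n-2$, on slightly larger open discs.
Apply the maximum principle to $h_1^{me_n}P_n$ on $\{|t|\le\lambda\}$ minus these discs, where $\lambda>1$.
For fixed $x\notin\Sigma_0$ with $|x|\le\lambda$, and for large $n$, we get
\[
c\,|h_1(x)|^m\le\max\bigl(\|h_1\|^m\theta^{n-2},\ |h_1|_\lambda^m\lambda^\ell\bigr),
\]
where $c>0$ and $\theta<1$ do not depend on $n,m,\lambda$.
Let $n$, then $m$, then $\lambda$ tend to infinity. We obtain $h_1=0$.

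For a function on $T\setminus\Sigma$, apply this to its coordinates in a Banach basis of $C$ over $E$.
Choose $\mathcal A$ with boundary circles away from $\Sigma$. The coordinates tend to zero on these circles, hence on $\mathcal A$.
So $h$ extends to a bounded function on $T$.

By \eqref{eq:Gauss} we have $h_s=0$ for $s<0$.
Given $\kappa>0$, approximate $h$ within $\kappa$ on a fixed circle $|t|=\lambda_0$ by an element of $L\otimes_kC$.
That element has well-ordered support, so $|h_s|\lambda_0^s\le\kappa$ for all small $s>0$.
By \eqref{eq:Gauss}, $h$ is therefore within $\kappa$ of its constant coefficient when $|t|$ is small.
\end{proof}

\section{A theorem of changing the untilt}\label{sec:untilt}
\begin{thm}\label{thm:untilt}
To each $s\in B_{d+1}^\times(S)$ which can be written as $Dt_y$, with $D\in Z(S)$, one can attach a Hecke module $\cV^+(s)$ over $R^+$. It is functorial in $S$, $F^\times$-equivariant in $s$, and independent of the factorization.
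Each factorization gives a Hecke equivariant map $\alpha_{D,y}\colon\cV^+(s)\to\cW^+_D$. These maps have the following properties.
\begin{enumerate}
\item For $b\in F^\times$ and $g\in W_F$, the maps $\alpha_{D,y}$ and $\alpha_{bD,gy}$ carry the isomorphism $\cV^+(s)\simeq\cV^+(b\,a(g)s)$ to the map induced by the action of $\diag(1,b)g$ on $H$.
\item If $t_y$ divides $D$ at no point of $S$, then $\alpha_{D,y}$ is an isomorphism.
\item Let $D'\in B_{d-1}^\times(L)$ have a simple zero $x$.
There are a Banach space $\mathcal B$ over $L$ and a morphism of bundles $\beta_z\colon\cW_{D't_z}\to\mathcal B\ho\cO$ on $T_L$ such that
\[
\beta_{gz}\circ\diag(1,a(g))g=\beta_z\circ\delta(g)\qquad(g\in W_F).
\]
Here $\delta(g)\in\T^\times$ is the action of the scalar matrix $a(g)$, multiplied by a character which depends only on $F$.
For each $L$-point $z$ not equivalent to $x$, the map $\alpha_{D't_z,z}$ is an isometry onto $\ker\beta_z$.
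\end{enumerate}
\end{thm}

The kernel and cokernel of $\alpha$ come from the Igusa variety, so we first compute its contribution.
Let $u\in U$ act on $A_y=A_\m\otimes_kR^+/\e$ through $ut_y\in B_1(S)$.

\begin{lem}\label{lem:Igusa}
The space $A_\m$ is naturally a module over $R'=k[\xi_1^{1/p^\infty},\dots,\xi_{d-1}^{1/p^\infty}]$, where the $\xi_j$ are coordinates on $B_{d-1}$.
\begin{enumerate}
\item If $t_y$ divides $D$ at no point, then $\Phi^i(A_y(\psi_D))=0$ for all $i$.
\item If $D=D't_y$, then $\Phi^i(A_y(\psi_D))\simeq\Tor_{d-i}^{R'}(A_\m,R^+/\e)$, where $R'\to R^+$ is evaluation at $D'$. In particular $\Phi^0(A_y(\psi_D))=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The formal group $B_1$ is the union of the affine group schemes $p^{-n}T_p\mathcal H$. Each of them is Cartier dual to $\mathcal H^\vee$, which is a formal group of dimension $d-1$.
So an action of $B_1$ makes $A$ an $R'$-module in which each element is killed by a power of $(\xi_1,\dots,\xi_{d-1})$.
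By (D2), we can normalize it so that $t\in B_1$ acts by $\Psi(-\xi t)$, where $\xi$ is the universal point.
This structure commutes with the Hecke algebra.

Let $Q$ be the completion of $R'\otimes_kR^+$ along $\mathfrak d=(\e,\xi_1,\dots,\xi_{d-1})$.
Then $A_y$ is a $\mathfrak d$-power torsion $Q$-module, and $\Lambda$ acts on $A_y(\psi_D)$ through the map $\Lambda\to Q$, $u\mapsto\Psi(u(D-\xi t_y))$.
Perfect rings are Tor-independent over a perfect ring \cite[Lemma~3.16]{BS}, and their derived and classical completions agree \cite[Proposition~2.1.11]{CeS}.
Hence \eqref{eq:Tor} gives
\[
\Phi^i(A_y(\psi_D))\simeq\Tor^Q_{d-i}(\overline Q,A_y),
\]
where $\overline Q$ is the $\mathfrak d$-adic completion of the perfect ring $Q/\n Q$.

Give $\overline Q$ the $\mathfrak d$-adic norm.
If $f^{p^n}\in\mathfrak d^{(m+d)p^n}$, then $f\in\mathfrak d^m$, by perfectness.
So an element of spectral radius zero is zero. Equivalently, an element which vanishes on the Berkovich spectrum of $\overline Q$ is zero.
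A point of this spectrum with $\e\ne0$ gives a point of $S$ and a solution of $D=\xi t_y$ at it.

In case (1) there is no solution, so $\e=0$ in $\overline Q$. Since $\overline Q$ is perfect, it is almost zero.
In case (2) the only solution is $\xi=D'$. So $\e$ kills the kernel of the surjection $\overline Q\to R^+$, which is therefore an almost isomorphism.
The last assertion holds because $R'$ has weak dimension at most $d-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:untilt}]
Let $\cY$ be the v-stack over $k$ which classifies $i\in\mathcal I$ together with an exact sequence of vector bundles
\[
0\to\sO\to\cE_i\to\sO(1)\to0.
\]
For $s\in B_{d+1}(S)$, the lifts of $s$ to $\cE_i(d)$ form a $B_d$-torsor on $\cY_S=\cY\times S$.
Let $\cL_s$ be the invertible $\cO^+$-module of functions on this torsor which transform by $\Psi^{-1}$.
No untilt occurs in these definitions.

Now let $s=Dt_y$.
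The kernel of $(e_1,e_2)$ at $y$ defines the Hodge--Tate map $X_y\to\mathbb P^1$.
Let $X_y^\infty$ be the fiber on which $e_1$ vanishes at $y$. Its complement $X_y^a$ lies over $\mathbb A^1$, on which $U$ acts by translations.
On $X_y^a$ the section $e_1$ vanishes nowhere, and there is a unique isomorphism $\cE_i/\sO e_1\simeq\sO(1)$ sending $e_2$ to $t_y$.
By (S2), the resulting map $X_y^a\to\cY_S$ is the $U$-torsor of lifts of $t_y$.
The lift $De_2$ of $s$ trivializes the pull-back of $\cL_s$, and identifies it $U$-equivariantly with $\cO^+(\psi_D)$.

Let $X(n)\subset X^a_y$ be the inverse image of the ball of radius $|\varpi|^{-n}$.
It is stable under $U_n$, and its closure is disjoint from the other translates of this closure.
So $\cY_S$ is a locally spatial diamond, exhausted by the quasi-compact open subspaces $X(n)/U_n$.
Write $H_c^i$ for the colimit of the cohomology groups of the extensions by zero from quasi-compact open subspaces. We define
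\[
\cV^+(s)=\varprojlim_jH^1_c(\cY_S,\cL_s/\e^j)_\m.
\]
Rescaling the map $\cE_i\to\sO(1)$ gives the $F^\times$-equivariance. A scalar matrix $c$ acts by multiplying the two maps in the sequence by $c$ and $c^{-1}$, and the lift of $s$ by $c$.

On $X_y^\infty$ the pair $(f_1,f_2)=(e_1/t_y,e_2)$ identifies $\cE_i$ with $\sO(1)\oplus\sO$, and $u\in U$ acts by $f_2\mapsto f_2+ut_yf_1$.
By (S3), the cohomology of $\cO^+/\e$ on $X_y^\infty$ is therefore $A\otimes R^+/\e$, in degree zero.
By (S4) and excision, $H^j_c(X_y^a,\cO^+/\e)_\m$ vanishes for $j\ne1$, and there is an exact sequence
\begin{equation}\label{eq:excision}
0\to A_y\to H^1_c(X_y^a,\cO^+/\e)_\m\to H\otimes R^+/\e\to0.
\end{equation}

Consider the Hochschild--Serre spectral sequences of $X(n)\to X(n)/U_n$ for the extensions by zero.
The inverse image of $X(n)/U_n$ in $X(n+1)$ is $U_{n+1}\times^{U_n}X(n)$. By Shapiro's lemma, the transition maps are thus given by corestriction.
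In the colimit we get
\[
H^{i+1}_c(\cY_S,\cL_s/\e)_\m\simeq\Phi^i\bigl(H^1_c(X_y^a,\cO^+/\e)_\m(\psi_D)\bigr).
\]
Since $\Phi^1(H\otimes-)=0$, the sequence \eqref{eq:excision} gives an exact sequence
\begin{multline}\label{eq:long}
0\to\Phi^0(A_y(\psi_D))\to H^1_c(\cY_S,\cL_s/\e)_\m\xrightarrow{\alpha}\cW^+_D/\e\\
\xrightarrow{\beta}\Phi^1(A_y(\psi_D))\to H^2_c(\cY_S,\cL_s/\e)_\m\to0.
\end{multline}
This defines $\alpha_{D,y}$.

Replace $(D,y)$ by $(bD,gy)$ and rescale $\cE_i\to\sO(1)$ by $b\,a(g)$.
Then the lift $e_2$ becomes $b^{-1}e_2$, and the lift $De_2$ is unchanged.
Together with (S4), this gives (1).
In the situation of (2), Lemma~\ref{lem:Igusa}(1) shows that $\alpha$ is an isomorphism, and also that the group $H^2_c$ in \eqref{eq:long} vanishes.

We prove (3).
Take $y=z$ and $D=D't_z$, with $z\in T_L(S)$.
By Lemma~\ref{lem:Igusa}(2), the first term of \eqref{eq:long} vanishes. For $\e\in L$, the target of $\beta$ is
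\[
\mathcal B_\e\otimes_{\cO_L}R^+,\qquad\mathcal B_\e=\Tor_{d-1}^{R'}(A_\m,\cO_L/\e),
\]
which does not depend on $z$.
Let $z$ be an $L$-point not equivalent to $x$.
Then $x$ is a simple zero of $s=D't_z^2$. Using the untilt $x$, we see that $\cV(s)$ is a Banach space and that $H^2_c$ vanishes.
So \eqref{eq:long} is a short exact sequence for every $\e$.
It follows that the $\mathcal B_\e$ are the reductions of the unit ball of a Banach space $\mathcal B$, and that $\alpha$ is an isometry onto $\ker\beta_z$.

Finally, $\diag(1,a(g))$ maps the sequence \eqref{eq:long} for $z$ to the one for $gz$.
It replaces $e_2$ by $a(g)e_2$, while $e_1=t_zf_1$ is replaced by $t_{gz}f_1=a(g)e_1$.
So on $A_\m$ it acts as the scalar matrix $a(g)$.
Together with the orientation character in \eqref{eq:Tor}, this gives the formula for $\beta_{gz}$.
\end{proof}

\section{Factorization}\label{sec:factor}
Put $Y=(\Spa C)^{d+1}$, with coordinates $\x=(x_0,\dots,x_d)$.
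At a point, call $x_i$ \emph{simple} if it is equivalent to no other coordinate.
Let $Y^\circ$ be the open subspace where all coordinates are simple.
It is dense in $Y$ after base change to any $L$, since the $F^\times$-orbits in the punctured disc are nowhere dense.

Put $\cV(\x)=\cV(\prod_jt_{x_j})$. Let $\cW_i(\x)$ be the value of $\cW$ at $\prod_{j\ne i}t_{x_j}$; it does not depend on $x_i$.
Theorem~\ref{thm:untilt} gives maps $\alpha_i\colon\cV\to\cW_i$, and $\alpha_i$ is invertible where $x_i$ is simple.
The group $\Gamma=W_F^{d+1}\rtimes S_{d+1}$ acts on $\cV$, compatibly with the $\alpha_i$.
The $i$-th factor $W_F$ acts on $\cW_i$ through its action on $H$.
A permutation which fixes $\x$ acts trivially on $\cV(\x)$.

\subsection{Outside the diagonals}
\begin{prop}\label{prop:generic}
There are a discrete $\T$-module $N$, with a smooth action of $G_F^{d+1}\rtimes S_{d+1}$, and a $\Gamma$-equivariant isomorphism $\iota\colon\cV\simeq N\ho_k\cO$ on $Y^\circ$.
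The action of $\End_\T(r)$ on $\cW_0\simeq\cV$ preserves $N$, and the $0$-th factor $G_F$ acts on $N$ through it.
\end{prop}
\begin{proof}
If $\x,\x'\in Y^\circ$ differ only in the $i$-th coordinate, put $\tau_i=\alpha_i^{-1}\alpha_i\colon\cV(\x)\to\cV(\x')$.
We claim that $\tau_i$ and $\tau_j$ commute for $i\ne j$.
It is enough to check this at an $L$-point.
Fix all coordinates except $x_i=z$, and fix the new value of $x_j$.
Then $\alpha_i\tau_j\alpha_i^{-1}$ is a family $\theta(z)$ of isometries between two fixed Banach spaces, with $z$ in some $T\setminus\Sigma$.
It satisfies $\theta(wz)=w\theta(z)w^{-1}$.
Each vector of $H$ has a finite Galois orbit, so $w^{n!}\to1$ strongly on both spaces.
By Lemma~\ref{lem:Liouville}, $\theta$ is constant. This is the claim.
The same argument applies to $\alpha_i\alpha_0^{-1}e\alpha_0\alpha_i^{-1}$, for $i\neq0$ and $e\in\End_\T(r)$. It shows that $\End_\T(r)$ commutes with every $\tau_i$.

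If no coordinate of $\x$ is equivalent to one of $\x'$, put $\tau(\x,\x')=\tau_d\cdots\tau_0$.
By the claim, this does not depend on the order, and it satisfies the cocycle condition.
Passing v-locally through a third point, we extend it to a $\Gamma$-equivariant cocycle on $Y^\circ\times Y^\circ$. For points which differ only in the $i$-th coordinate it equals $\tau_i$.
Let $N$ be the $k$-vector space of sections of $\cV$ on $Y^\circ$ which are compatible with $\tau$.

We show that $N\ho\cO\simeq\cV$; for bundles of finite rank, compare \cite{Ans}.
Fix $\y\in Y^\circ(C)$ and put $V=\cV(\y)$.
For $z\colon S\to\Spa C$, write $\y z\in Y^\circ(S)$ for the composite.
The map $\varphi=\tau(\y w,\y)w^*$ is a semilinear bijection of $V$ with $|\varphi v|=|v|^q$.
So the nonzero elements of the $k$-vector space $V^\varphi$ have norm one.
Since $C$ has residue field $k$, the map $V^\varphi\ho C\to V$ is isometric.

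For $v\in V$, consider the bounded $V$-valued function $h_v(z)=\tau(\y z,\y)z^*v$ on $T_C$.
By the cocycle condition it is fixed by $\varphi\otimes1$, so its coefficients lie in $V^\varphi$.
By \eqref{eq:Gauss}, a continuous functional which kills $V^\varphi$ kills $h_v$, and hence kills $v=h_v(\mathrm{id})$.
Therefore $V=V^\varphi\ho C$.
If $v\in V^\varphi$, then $h_v(wz)=h_v(z)$, so $h_v$ is constant by Lemma~\ref{lem:Liouville}.
Then $\tau(\y z,\x)z^*v$ does not depend on $z$, and it defines an element of $N$.
Conversely, the value at $\y$ of an element of $N$ is fixed by $\varphi$.
So $N=V^\varphi$, and $N\ho\cO\to\cV$ is an isomorphism at $\y$. By transport along $\tau$, it is an isomorphism everywhere.

For $n\in N$, the section $\alpha_i(n)$ does not depend on $x_i$. So the $i$-th factor $W_F$ acts on $n$ through $H$.
An element of $N$ of norm less than one is zero.
Hence smoothness and discreteness pass from $H$ to $N$.
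\end{proof}

\subsection{On the diagonals}
\begin{lem}\label{lem:extend}
The map $\iota\alpha_i^{-1}$ extends uniquely to a morphism $\iota_i\colon\cW_i\to N\ho\cO$ on $Y$.
It does not depend on $x_i$, and the $\iota_i$ are compatible with $\Gamma$ and $\T$.
The map $\iota_0$ commutes with $\End_\T(r)$. Where $x_d$ is simple, we have $\iota_0\alpha_0=\iota_d\alpha_d$.
\end{lem}
\begin{proof}
Working v-locally, choose $\y\in Y^\circ$ with no coordinate equivalent to one of $\x$.
Replace $x_i$ by $y_i$ and apply $\alpha_i^{-1}$.
Then replace the other $x_j$ by $y_j$ one at a time, applying $\alpha_j^{-1}\alpha_j$.
This is possible because each new coordinate is simple.
Finally apply $\iota$ at $\y$.
For $\x\in Y^\circ$ the composite is $\iota\alpha_i^{-1}$.
By Lemma~\ref{lem:bundle}(3), it is independent of $\y$, so it descends to $Y$.
The remaining assertions hold on $Y^\circ$, and they extend by the same lemma.
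\end{proof}

After translating by $W_F^{d+1}$, we assume from now on that equivalent coordinates of a point are equal.
We say that a point $(x_1,\dots,x_d)$ is \emph{good} if $\iota_0$ is an isometry there, with image $N^{\mathfrak S}\ho L$, where $\mathfrak S\subset S_d$ is its stabilizer.
The image is always contained in this subspace, by equivariance.
Points with distinct coordinates are good.
Let $\sigma$ be the transposition $(0\,1)$. For $g\in W_F$, let $(g,g)$ act through the factors $0$ and $1$.

\begin{lem}\label{lem:boundary}
Let $x_2,\dots,x_d$ be $L$-points, with stabilizer $\mathfrak S'\subset S_{d-1}$, such that $x_d$ differs from the others.
Assume that $(z,x_2,\dots,x_d)$ is good for all points $z$, over extensions of $L$, which are equivalent to no $x_j$.
Let $\beta$ be the map of Theorem~\ref{thm:untilt}(3) for $D'=t_{x_2}\cdots t_{x_d}$.
Then there is a linear map $b\colon N^{\mathfrak S'}\ho L\to\mathcal B$ with $\beta_z=b\iota_0$ for all $z\in T$.
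It kills $((g,g)-\delta(g))N^{\mathfrak S'}$ for each $g\in W_F$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the union of the orbits of the $x_j$.
By Lemma~\ref{lem:bundle}(2), $\iota_0$ is an isomorphism onto $N^{\mathfrak S'}\ho\cO$ on $T\setminus\Sigma$.
For $n\in N^{\mathfrak S'}$, the function $h_n=\beta\iota_0^{-1}(n)$ has norm at most one. By Theorem~\ref{thm:untilt}(3) it satisfies
\[
h_{(g,g)n}(gz)=h_{\delta(g)n}(z).
\]
For some positive power $g$ of $w$, both $(g,g)$ and $\delta(g)$ fix $n$.
So $h_n$ is a constant $b(n)$, by Lemma~\ref{lem:Liouville}. The displayed formula now gives the last assertion.
The identity $\beta=b\iota_0$ extends across $\Sigma$ by Lemma~\ref{lem:bundle}(3).
\end{proof}

In the rest of the paper we assume that $\End_{G_F}(\rho)=k$. Tensor powers of $r$ are taken over $\T$.

\begin{prop}\label{prop:factor}
There is a discrete $\T$-module $M$ such that $N\simeq r^{\otimes(d+1)}\otimes_\T M$, where $\Gamma$ acts in the natural way on $r^{\otimes(d+1)}$ and trivially on $M$.
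Moreover $\delta=\det r$ on $M$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:boundary} with $z,x_2,\dots,x_d$ distinct.
At $(z,z,x_2,\dots,x_d)$, the kernel of $b$ is the image of $\iota_0\alpha_0=\iota_d\alpha_d$. This image is fixed by $\sigma$.
Hence
\begin{equation}\label{eq:sym}
((g,g)-\delta(g))N\subset N^\sigma\qquad(g\in W_F).
\end{equation}

The semisimplification of $\rho$ is not scalar, so some $\rho(g_0)$ has distinct eigenvalues.
Choose a basis of $r$ in which $r(g_0)=\diag(\lambda,\mu)$. Then $\lambda-\mu\in\T^\times$.
The $d+1$ copies of $g_0$ give a decomposition $N=\bigoplus_JN_J$, where $J\subset\{0,\dots,d\}$ is the set of factors in which the eigenvalue is $\mu$.
For $0\notin J$, a matrix unit of $\End_\T(r)$ gives isomorphisms $N_J\simeq N_{J\cup\{0\}}$, and they commute with $S_d$.

Suppose that $\lambda\mu-\delta(g_0)$ is a unit.
Then by \eqref{eq:sym}, $\sigma$ fixes $N_J$ pointwise whenever $\sigma J\ne J$. So these $N_J$ vanish. Hence $N=0$, and there is nothing to prove.

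Otherwise $\lambda^2-\delta(g_0)$ and $\mu^2-\delta(g_0)$ are units, and $\sigma$ is trivial on $N_J$ whenever $\sigma J=J$.
By conjugation, the whole stabilizer of $J$ in $S_{d+1}$ is trivial on $N_J$.
Hence the $N_J$ with $\#J=j$ are canonically identified with one module $M_j$.
The matrix unit induces an isomorphism $M_j\simeq M_{j+1}$ which is independent of $J$.
We obtain $N\simeq r^{\otimes(d+1)}\otimes M$, compatibly with $S_{d+1}$ and with $\End_\T(r)$ in the factor $0$.
This isomorphism is then compatible with $\Gamma$.

For the last assertion, apply \eqref{eq:sym} to an element $n$ with $\sigma n=-n$.
Then $(\det r(g)-\delta(g))n$ is both symmetric and antisymmetric. It is zero, since $p>2$.
\end{proof}

\begin{prop}\label{prop:good}
Every point is good.
\end{prop}
\begin{proof}
We use descending induction on the number of distinct coordinates.
By symmetry, it is enough to consider $\iota_d$ at a point $(x_0,\dots,x_{d-1})$ with $x_0=x_1$.
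Let $\mathfrak S$ be its stabilizer, and choose $x_d$ simple.
Then $\iota_d=\iota_0\alpha_0\alpha_d^{-1}$.
By induction $(x_1,\dots,x_d)$ is good, and $\alpha_0$ is an isometry onto $\ker\beta_{x_1}$ by Theorem~\ref{thm:untilt}(3).
So $\iota_d$ is an isometry.

The hypothesis of Lemma~\ref{lem:boundary} also holds by induction.
Since $p>2$ and $\rho$ has scalar endomorphisms, the self-dual representation $\operatorname{Sym}^2\rho\otimes\det\rho^{-1}$ has no coinvariants.
By Nakayama's lemma and Proposition~\ref{prop:factor}, the spaces $((g,g)-\delta(g))N^{\mathfrak S'}$ therefore span $(N^{\mathfrak S'})^\sigma$.
This contains $N^{\mathfrak S}$, so $b$ kills $N^{\mathfrak S}$.

Let $n\in N^{\mathfrak S}$. Since $(x_1,\dots,x_d)$ is good, $n=\iota_0(v)$ for some $v$.
Then $\beta_{x_1}(v)=b(n)=0$. So $v$ is in the image of $\alpha_0$, and $n$ is in the image of $\iota_d$.
\end{proof}

\section{Locality theorem}\label{sec:locality}
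\subsection{The restriction to $P$}
Let $M'$ be a discrete $\T$-module.
The representation $r^{\otimes d}\otimes_\T M'$ of $G_F^d\rtimes S_d$ defines an $S_d$-equivariant \'etale sheaf $\mathbb L(M')$ on $(\Div^1)^d$.
Let $\mathcal F(M')$ be the pull-back of $(\add_*\mathbb L(M'))^{S_d}$ to $Z$.
By (D3), its stalk at a divisor with multiplicities $m_1,\dots,m_l$ is
\[
(r^{\otimes d}\otimes M')^{\prod S_{m_j}}=\bigotimes_j(r^{\otimes m_j})^{S_{m_j}}\otimes_\T M'.
\]
The first factor on the right is free over $\T$. So $\mathcal F$ is exact and commutes with filtered colimits.
The sheaf $\rho^{(d)}$ of the introduction is by definition $\mathcal F(k)$. It depends only on $\rho$.
Put
\[
\sP^i(M')=H^i(Z,\mathcal F(M')\otimes_k\cO/\cO^+)\otimes\eta^{-1}.
\]
This is a representation of $P$: the group $F^\times$ acts by equivariance, and $u\in U$ acts by the function $D\mapsto\psi_D(u)^{-1}$.
We have $\sP(\rho)=\sP^{d-1}(k)$.

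\begin{thm}\label{thm:mirabolic}
We have $\Pi\approx\sP^{d-1}(M)$ and $\pi\approx\sP(\rho)\otimes M[\m]$, and $M[\m]\ne0$.
The central character of $\pi$ depends only on $\det\rho$.
\end{thm}
\begin{proof}
Cut $\iota_0$ by a rank one idempotent of $\End_\T(r)$.
We get a morphism from the pull-back of $\cW(\Pi)$ to $(r^{\otimes d}\otimes M)\ho\cO$ on $(\Spa C)^d$, which is equivariant for $W_F^d\rtimes S_d$.
By descent and adjunction it gives an $F^\times$-equivariant map
\[
\cW(\Pi)/\cW^+(\Pi)\to\mathcal F(M)\otimes\cO/\cO^+
\]
on $Z$. Here we use the projection formula for $\add$, which is checked on stalks by (D3).
By Proposition~\ref{prop:good}, this map is an almost isomorphism on stalks.
So Proposition~\ref{prop:inversion} gives $\Pi\approx\sP^{d-1}(M)$, and $\sP^i(M)\approx0$ for $i\ne d-1$.
Since $\Pi$ is nonzero and injective for $U_0$, the group $U$ acts nontrivially on it. Hence $M\ne0$, and so $M[\m]\ne0$.

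The $\sP^i$ form a cohomological functor. They commute with filtered colimits, because $Z$ is quasi-compact and quasi-separated.
Let $i\le d-1$, and assume that $\sP^j(k)\approx0$ for $j<i$.
By d\'evissage $\sP^{i-1}\approx0$ identically, so $\sP^i$ is left exact in the quotient category.
Since $\m\T$ is finitely generated, we get
\[
\sP^i(k)\otimes M[\m]=\sP^i(M[\m])\approx\sP^i(M)[\m].
\]
For $i<d-1$ this shows $\sP^i(k)\approx0$, so we can proceed by induction.
For $i=d-1$ it is the assertion on $\pi$.
The last statement follows from $\delta=\det r$.
\end{proof}

\subsection{From $P$ to $G$}
We use repeatedly that a smooth vector which is fixed by $U$ is fixed by $\SL_2(F)$.
The next lemma is a variant of the arguments in \cite{Pas}.

\begin{lem}\label{lem:Borel}
Let $V\ne0$ be a $B$-stable subspace of an admissible representation of $G$.
There is a nonzero $G$-subrepresentation $V_1$ with $\n V_1\subset V$.
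\end{lem}
\begin{proof}
Let $I_1$ be the upper triangular pro-$p$ Iwahori subgroup.
After applying a power of $\diag(\varpi,1)$, a given $v\in V\setminus\{0\}$ is fixed by the lower unipotent part of $I_1$.
Then $k[I_1]v=k[I_1\cap B]v\subset V$, so $V^{I_1}\ne0$.
This space has finite dimension. Hence we can choose $v\ne0$ in it and $\lambda\in k$ with
\[
\lambda v=\sum_c\begin{pmatrix}\varpi&c\\0&1\end{pmatrix}v,
\]
where $c$ runs over the Teichm\"uller representatives.
Put $s=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For $c\ne0$ we have
\[
s\begin{pmatrix}\varpi&c\\0&1\end{pmatrix}=\begin{pmatrix}-\varpi/c&1\\0&c\end{pmatrix}\begin{pmatrix}1&0\\\varpi/c&1\end{pmatrix}\in BI_1.
\]
Therefore $\diag(1,\varpi)sv\equiv\lambda sv$ modulo $V$.
So the stabilizer in $U$ of the class of $sv$ is open and stable under $\varpi^{\pm1}$. It is thus equal to $U$.
Since $G=BI_1\cup BsI_1$, we can take $V_1=k[G]v$.
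\end{proof}

Call a representation $\pi'$ of $G$ \emph{saturated} if $H^i(\SL_2(F),\pi')=0$ for $i=0,1$.

\begin{prop}\label{prop:ff}
Let $\pi_1,\pi_2$ be admissible representations of $G$ with the same central character, and assume that $\pi_2$ is saturated.
Then $\Hom_G(\pi_1,\pi_2)$ equals the space of morphisms in the quotient category of $k[P]$-modules.
\end{prop}
\begin{proof}
Since $\pi_2^U=0$, the latter space is $\Hom_P(\n\pi_1,\pi_2)$, and restriction to $\n\pi_1$ is injective.
Let $V\subset\pi_1\oplus\pi_2$ be the graph of an element of this space.
It is $B$-stable, and $\n V=V$.
Let $V'$ be the largest $G$-subrepresentation with $\n V'\subset V$.

We claim that $V\subset V'$.
If not, apply Lemma~\ref{lem:Borel} to the image of $V$ in the admissible representation $(\pi_1\oplus\pi_2)/V'$.
We get a subrepresentation $V''\supsetneq V'$ with $\n V''\subset V+V'$.
Then $\n V''=\n^2V''\subset V$, which is a contradiction.

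We have $\n(V'\cap\pi_2)\subset V\cap\pi_2=0$, so $V'\cap\pi_2=0$.
Hence $V'$ is the graph of a $G$-homomorphism, defined on a subrepresentation $\pi_1'\supset\n\pi_1$.
The group $\SL_2(F)$ acts trivially on $\pi_1/\pi_1'$.
As $\pi_2$ is saturated, the homomorphism has a unique $\SL_2(F)$-equivariant extension to $\pi_1$.
By uniqueness, the extension is $G$-equivariant.
\end{proof}

\begin{lem}\label{lem:saturated}
If the semisimplification of $\rho$ is not a twist of $1\oplus\omega$, then $\pi$ is saturated.
\end{lem}
\begin{proof}
The quotient $\Pi/\pi$ embeds in a finite sum of copies of $\Pi$. So it suffices to prove that $H$ is saturated.
Put $G^0=\det^{-1}(\cO_F^\times)$.
A nonzero smooth representation of $\cO_F^\times$ contains a character $\chi$.
By inflation and restriction, it is therefore enough to prove that $H^i(G^0,H\otimes\chi\circ\det)=0$ for all $\chi$ and $i$.

The group $G^0$ is the amalgam of two maximal compact subgroups $K,K'$ along an Iwahori subgroup $I$, and $H$ is injective for each of them.
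So we have to show that
\[
(H\otimes\chi)^K\oplus(H\otimes\chi)^{K'}\to(H\otimes\chi)^I
\]
is bijective.
This map is the reduction of the degeneracy map on the localized cohomology with coefficients in the Teichm\"uller lift of $\chi$. These cohomology groups are free over the Witt vectors of $k$.
The composite with the trace maps has determinant $(q+1)^2-T_v^2/S_v$, where $T_v,S_v$ are the usual Hecke operators.
If this determinant is not invertible, some eigenform has $T_v^2\equiv S_v$.
If it is invertible, the degeneracy map is split injective. A nonzero cokernel then gives an eigenform which is a twist of the Steinberg representation at $v$.

In both cases we apply local-global compatibility at $p$ \cite{Car}.
It gives a lift of $\rho$ which, after a twist, is semistable with Hodge--Tate weights $\{0,1\}$ and Frobenius eigenvalues $\lambda,q\lambda'$. Here $\lambda$ and $\lambda'$ are congruent units.
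Such a representation is ordinary, and its semisimplified reduction is a twist of $1\oplus\omega$.
This contradicts the assumption.
\end{proof}

\subsection{Main theorem and a corollary}
\begin{thm}\label{thm:main}
Let $\rho$ be as in Theorem~\ref{thm:A}, and assume that it arises from a global datum.
Up to isomorphism, there is a unique saturated admissible representation $\pi(\rho)$ of $G$ which has the central character of Theorem~\ref{thm:mirabolic} and satisfies $\pi(\rho)\approx\sP(\rho)$.
For every global datum which gives $\rho$, we have $\pi\simeq\pi(\rho)^{\oplus m}$ with $1\le m<\infty$.
\end{thm}
\begin{proof}
Uniqueness follows from Proposition~\ref{prop:ff}.
Take any global datum which gives $\rho$.
By Theorem~\ref{thm:mirabolic} we have $\pi\approx\sP(\rho)\otimes M[\m]$, and $\pi$ is saturated by Lemma~\ref{lem:saturated}.
So Proposition~\ref{prop:ff} gives a unital homomorphism $\End_k(M[\m])\to\End_G(\pi)$.
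It is injective, since $\pi\ne0$ and $\pi^U=0$ imply $\sP(\rho)\not\approx0$.

Each nonzero direct summand of $\pi$ contributes to the finite dimensional space $\pi^{I_1}$.
Hence $m=\dim M[\m]$ is finite.
The matrix units then decompose $\pi$ into $m$ isomorphic summands.
Each summand is admissible, saturated and $\approx\sP(\rho)$.
This proves both the existence of $\pi(\rho)$ and the last assertion.
\end{proof}

Theorem~\ref{thm:A} follows, since it is empty for a $\rho$ which arises from no global datum.

\begin{cor}
Let $\pi$ and $\pi'$ come from two global data, possibly over different CM fields, with the same $\rho$ as in Theorem~\ref{thm:A}.
Then $\pi$ and $\pi'$ have the same irreducible subquotients, in particular the same supersingular ones.
If one irreducible representation of $\GL_2(\cO_F)$ occurs in the $\GL_2(\cO_F)$-socles of $\pi$ and $\pi'$ with the same nonzero multiplicity, then $\pi\simeq\pi'$.
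\end{cor}
\begin{proof}
Both are nonzero multiples of $\pi(\rho)$, and the last hypothesis says that the two multiples agree.
\end{proof}

\end{document}
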